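\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Lp}{\mathcal L_\psi}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Mon}{Mon}

\title[The Error Term in the Moment Conjectures]{The Error Term in the Moment Conjectures for the Function Field Analogue of the Riemann Zeta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

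\begin{document}

\begin{abstract}
The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith predicts all the lower order terms in the $2k$-th moment of the Riemann zeta function up to height $T$. Over $\F_q[X]$, the analogous moment is a sum over about $T=q^n$ Dirichlet characters. We prove the prediction for this sum, for every $k$, with error $O(T^{2/3+\varepsilon})$, provided the characteristic exceeds $kn$. The exponent is independent of $k$, and is smaller than the exponent $3/4$ that has been proposed for the sixth moment.

Sawin had reduced the problem to a vanishing hypothesis in cohomology, depending on a width $w$. We show that in these characteristics his hypothesis holds with $w=n/3+O_k(1)$, and that the constant $1/3$ is optimal from the sixth moment on.

The proof assembles the moments for all conductors into one braided Hopf algebra, built from vanishing cycles. It then uses Kharchenko's Poincar\'e--Birkhoff--Witt theorem and Bott's theorem on the Grassmannian.
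\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}
Our subject is the following refinement of the Keating--Snaith conjecture.

\begin{conj}[see \cite{CFKRS}]\label{conj}
For each integer $k\ge1$ there is an explicit polynomial $P_k$ of degree $k^2$ such that
\[
\int_0^T|\zeta(\tfrac12+it)|^{2k}\,dt=\int_0^TP_k\Bigl(\log\frac t{2\pi}\Bigr)dt+O(T^{1/2+\varepsilon}).
\]
\end{conj}

The main term is well understood. In particular, Dehaye \cite{De} expressed each coefficient of $P_k$ as a sum over pairs of partitions. His method is to expand the arithmetic factor in Schur functions and apply a lemma of Bump and Gamburd \cite{BG}.

The error term is disputed. It is known for $k=1$, and for $k=2$ it is known with $T^{2/3+\varepsilon}$ in place of $T^{1/2+\varepsilon}$ (see \cite{Mo}). For $k=3$, Ivi\'c \cite{Iv} and Motohashi \cite{Mo} have suggested that the true size of the error is about $T^{3/4}$.

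Over function fields, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW}, together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}, proved the moment conjectures for quadratic characters when $q$ is large, with a small power saving. In that family the exponent $3/4$ does occur, already in the third moment \cite{Di}. For the family that corresponds to $\zeta$, Katz \cite{Ka} obtained the random matrix prediction as $q\to\infty$ with fixed conductor. That limit does not see the arithmetic factor. Sawin \cite{Sa} then derived the full prediction from a hypothesis that we now recall.

\subsection{Motivation}
Let $\F_q$ have characteristic $p$, let $n\ge2$, and put $N=n-1$ throughout. Let $\mathcal S_n$ be the set of characters of the monic polynomials in $\F_q[X]$ that depend only on the $n$ coefficients following the leading one, and do depend on the last of these. There are $q^n-q^{n-1}$ such characters. They are ramified only at infinity, like $m\mapsto m^{it}$ with $t\asymp q^n$. Their $L$-functions satisfy
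\[
L(s,\chi)=\epsilon_\chi q^{N(1/2-s)}L(1-s,\bar\chi).
\]
The set $\mathcal S_n$ consists of the $\F_q$-points of an $n$-dimensional variety $\Prim_n$. The $L$-functions are the characteristic polynomials of Frobenius on a lisse sheaf $E$ of rank $N$ on it \cite{Ka}. Cohomology is always taken over an algebraically closed field.

Sawin's \emph{Hypothesis} $\mathrm H(n,r,\tilde r,w)$ concerns the geometrically irreducible summands $\mathcal F$ of the sheaves $(\det E)^{-\tilde r}\otimes\bigotimes_{i=1}^{r+\tilde r}\wedge^{d_i}E$. It says that $H^j_c(\Prim_n,\mathcal F)=0$ for $j>n+w$, unless $\mathcal F$ is a geometric summand of some $E^{\otimes a}\otimes(E^\vee)^{\otimes b}$ with $a,b\le N$. Sawin proved a nontrivial case of it for $\tilde r=1$, whereas the $2k$-th absolute moment needs $r=\tilde r=k$. He also raised the possibility that it holds with bounded $w$, which would give the error term of Conjecture~\ref{conj}. We would like to know which $w$ are admissible, and whether the exponent $3/4$ appears in this family.

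To write down the prediction, let $\cD$ be an alphabet of $2k$ shifts. For a splitting $\cD=\cA\sqcup\cB$ with $|\cA|=|\cB|=k$, set
\[
Z(\cA;\cB)=\sum\ \prod_{\alpha\in\cA}|f_\alpha|^{-1/2-\alpha}\prod_{\beta\in\cB}|f_\beta|^{-1/2+\beta}.
\]
The sum runs over monic polynomials with $\prod f_\alpha/\prod f_\beta\in X^{\Z}$, and is continued meromorphically. Let $Z_0$ be the subsum with $\prod f_\alpha=\prod f_\beta$, and define
\[
P_{k,q}(N)=\lim_{\cD\to0}\ \sum_{\cA\sqcup\cB=\cD}q^{-N\sum_{\beta}\beta}\,Z_0(\cA;\cB).
\]
This is a polynomial of degree $k^2$. It is defined exactly as $P_k$ is, with the primes of $\F_q[X]$ in place of the rational primes and $q^N$ in place of $t/2\pi$.

\subsection{Statement of the main results}
The symbol $C_k$ denotes a constant that depends only on $k$, and is not always the same.

\begin{thm}\label{thm.main}
Let $k\ge1$, $n>2k+1$ and $p>kn$. For purely imaginary shifts,
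\begin{multline}\label{eq.main}
\frac1{|\mathcal S_n|}\sum_{\chi\in\mathcal S_n}\epsilon_\chi^{-k}\prod_{\delta\in\cD}L(\tfrac12+\delta,\chi)
=\sum_{\cA\sqcup\cB=\cD}q^{-N\sum_\beta\beta}Z(\cA;\cB)\\
+O_k\bigl(n^{2k}(k+2)^{(k+1)n}q^{-n/3+C_k}\bigr).
\end{multline}
In particular, if $n\ge n_0(k,\varepsilon)$ and $T=q^n$, then uniformly in $q$,
\begin{equation}\label{eq.zeta}
\sum_{\chi\in\mathcal S_n}\frac{\log q}{2\pi}\int_0^{2\pi/\log q}|L(\tfrac12+it,\chi)|^{2k}\,dt=|\mathcal S_n|\,P_{k,q}(N)+O(T^{2/3+\varepsilon}).
\end{equation}
\end{thm}

So all the lower order terms are correct, and no moment has a fluctuation of size $T^{3/4}$. Theorem~\ref{thm.main} comes from the first part of the next result.

\begin{thm}\label{thm.hyp}
\textup{(i)} If $r,\tilde r\le k$ and $p>kn$, then $\mathrm H(n,r,\tilde r,w)$ holds for $w\ge n/3+C_k$.

\textup{(ii)} If $r\ge3$, $\tilde r\ge2$, $p>n\ge4$ and $n\equiv1\pmod3$, then $\mathrm H(n,r,\tilde r,w)$ fails for every $w<(n-1)/3$.
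\end{thm}

We fall short of the full analogue of Conjecture~\ref{conj} in two respects. First, the characteristic has to grow linearly with $n$, so $q$ cannot be held fixed. Second, our exponent is $2/3$ and not $1/2$. Part (ii) shows that $2/3$ is the limit of what Sawin's hypothesis can give. It does not give a lower bound for the error itself.

Several ideas in the proof come from earlier work. The plan of pairing a stable computation with a uniform vanishing range is that of \cite{BDPW,MPPR}. The varieties $\Omega$ of Section~\ref{sec.complex} are of the kind studied by Hast and Matei \cite{HM} and by Sawin, and our use of tame covers follows \cite{EVW}. Braided Hopf algebras were brought into arithmetic statistics by Ellenberg, Tran and Westerland \cite{ETW}. Ma \cite{Ma} has recently obtained optimal vanishing slopes for braid group homology, with applications to other character sums. The passage from a vanishing line to a stable range is in the spirit of \cite{GKRW}. What is new here is the Hopf algebra attached to the unitary moments, and the sign in its degree $2$ part that produces the constant $1/3$.

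\subsection{Structure of the paper}
Section~\ref{sec.ess} collects the results that we quote. Section~\ref{sec.complex} turns the problem into one about vanishing cycles over $\C$. Section~\ref{sec.diag} treats the range where only diagonal terms occur. In Section~\ref{sec.hopf} we construct the Hopf algebra, and in Section~\ref{sec.slope} we bound its homology. Section~\ref{sec.vanish} combines these steps into a vanishing theorem. Theorems~\ref{thm.main} and~\ref{thm.hyp} are proved in Section~\ref{sec.proofs}.

\section{Essential Background}\label{sec.ess}

\subsection{Essentials on partitions}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_N)$ be a dominant weight of $\GL_N$. Its positive entries form a partition $\lambda^+$, and the absolute values of its negative entries form a partition $\lambda^-$. We call $|\lambda^+|-|\lambda^-|$ the \emph{charge} of $\lambda$, and put
\[
\|\lambda\|=\max(|\lambda^+|,|\lambda^-|).
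\]
We say that $\lambda$ is \emph{$k$-bounded} if all $|\lambda_i|\le k$. In that case $\nu=\nu(\lambda)$ denotes the conjugate of the partition $(\lambda_1+k,\dots,\lambda_N+k)$. It has at most $2k$ parts, and
\begin{equation}\label{eq.tail}
|\lambda^+|=\nu_{k+1}+\dots+\nu_{2k}.
\end{equation}

Write $E_\lambda$ for the sheaf obtained from $E$ through the irreducible representation of highest weight $\lambda$. For a tuple $\bd$ of nonnegative integers, put $\wedge^{\bd}E=\bigotimes_i\wedge^{d_i}E$. Let $\mathbf S_\nu$ be the irreducible representation of $\GL_{2k}(\C)$ of highest weight $\nu$. For $\bd\in\mathbb N^{2k}$, the dual Cauchy identity reads
\begin{equation}\label{eq.cauchy}
\wedge^{\bd}E\otimes(\det E)^{-k}=\bigoplus_{\lambda\ k\text{-bounded}}E_\lambda\otimes(\mathbf S_{\nu(\lambda)})_{\bd},
\end{equation}
where the subscript $\bd$ denotes a weight space.

We also need Koike's formula \cite{Ko}, in generating function form. Let $y,z$ be two alphabets of $k$ variables, and let a prime denote conjugation. For $k$-bounded $\lambda$, the class of $E_\lambda$ in the representation ring is the coefficient of the product of Schur functions $s_{(\lambda^+)'}(y)s_{(\lambda^-)'}(z)$ in
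\begin{equation}\label{eq.koike}
\prod_{i,j}(1-y_iz_j)\sum_{\bd,\be\in\mathbb N^k}[\wedge^{\bd}E\otimes\wedge^{\be}E^\vee]\,y^{\bd}z^{\be}.
\end{equation}
Only terms with $|\bd|\le|\lambda^+|$ and $|\be|\le|\lambda^-|$ contribute to this coefficient.

Finally, let $\mathrm{Gr}$ be the Grassmannian of $k$-planes in $\C^{2k}$. The irreducible homogeneous bundles $\mathcal E_{\alpha,\beta}$ on it are indexed by pairs of dominant weights of $\GL_k$. Put $\rho=(2k-1,\dots,1,0)$. \emph{Bott's theorem} \cite[\S4.1]{We} says that $H^*(\mathrm{Gr},\mathcal E_{\alpha,\beta}(N))$ is either zero or the dual of $\mathbf S_\nu$, where
\begin{equation}\label{eq.bott}
\nu+\rho\ \text{ is the decreasing rearrangement of }\ (\alpha_1+N,\dots,\alpha_k+N,\beta)+\rho.
\end{equation}
For large $N$ no rearrangement is needed, and the cohomology is nonzero and lies in degree $0$. The Bump--Gamburd lemma, in the form used in \cite{De}, is this theorem at the level of Euler characteristics.

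\subsection{Essentials on the family}
From now on $p>n$. Fix a nontrivial additive character $\psi$, with Artin--Schreier sheaf $\Lp$. Then $\Prim_n$ is the space of polynomials $a$ of degree $n$ with $a(0)=0$. The character attached to $a$ is $f\mapsto\psi(\sum_{f(x)=0}a(x))$, and the stalk of $E$ at $a$ is $H^1_c(\mathbb A^1,\Lp(a))$. By the K\"unneth formula,
\begin{equation}\label{eq.wedge}
\wedge^dE[-d]=R\mathrm{pr}_!\,\Lp\Bigl(\sum_{f(x)=0}a(x)\Bigr),
\end{equation}
where $\mathrm{pr}$ forgets a monic polynomial $f$ of degree $d$. Geometrically, $E^\vee$ is obtained by replacing $a$ with $-a$. The geometric monodromy group of $E$ contains $\mathrm{SL}_N$ if $n\ge4$, and also if $n=3$ and $p$ is large \cite{Ka}.

Let $\Mon_n\cong\mathbb A^N$ be the locus where $a'$ is monic. The numbers that we have to control are
\[
b_i(N,\lambda)=\dim H_c^{2N-i}(\Mon_n,E_\lambda).
\]
Rescaling $X$ identifies all the geometric fibres of the leading coefficient map $\Prim_n\to\Gm$, compatibly with $E$. Hence the statement on monodromy also holds on $\Mon_n$. Moreover,
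\begin{equation}\label{eq.leray}
b_i(N,\lambda)=0\ \text{ for all } i\le i_0\quad\Longrightarrow\quad H_c^{j}(\Prim_n,E_\lambda)=0\ \text{ for all } j\ge2n-i_0.
\end{equation}

\begin{lemma}\label{lem.det}
On $\Mon_n$, the sheaf $\det E$ is geometrically isomorphic to $\Lp(\sum_{a'(r)=0}a(r))$.
\end{lemma}

\begin{proof}
Apply \eqref{eq.wedge} with $d=N$, using the power sums $\mathfrak p_1,\dots,\mathfrak p_N$ of the roots of $f$ as coordinates. The phase is $\mathfrak p_n/n$ plus a linear form. Here $\mathfrak p_n$ is a weighted homogeneous polynomial of degree $n$ in the coordinates, and each $\mathfrak p_j\mathfrak p_{n-j}$ occurs in it with nonzero coefficient.

The phase is therefore affine in the $\mathfrak p_j$ with $j>n/2$. Integrating these out fixes the $\mathfrak p_j$ with $j<n/2$, by a triangular system. If $n$ is even, a Gauss sum in $\mathfrak p_{n/2}$ remains, with constant leading coefficient. The result is $\Lp$ of the value of the phase at a critical point. Finally, $f=a'$ is a critical point. This is clear when $a'$ is squarefree, and follows in general by density.
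\end{proof}

\subsection{Essentials on vanishing cycles}
For a holomorphic function $W$ on a complex manifold $Y$, put
\[
\phi_W=(R\Gamma_{\{\operatorname{Re}W\ge0\}}\C)|_{\{W=0\}}.
\]
This complex is supported on the critical locus, and $\phi_W[\dim Y]$ is perverse. Suppose that $Y$ is an affine space and $W$ is weighted homogeneous of degree $n$ for positive integer weights. Then the stalk at the origin is $H^*(Y,W^{-1}(1))$, and the monodromy on it has order dividing $n$.

The inclusion of supports induces the \emph{Thom--Sebastiani isomorphism} from $\phi_{W_1}\boxtimes\phi_{W_2}$ to the restriction of $\phi_{W_1+W_2}$ to $\{W_1=W_2=0\}$ \cite{Mas}. By its definition it is associative and commutative.

\subsection{Essentials on braided Hopf algebras}\label{sec.esshopf}
Let $\cV$ be a $\C$-linear abelian braided category with biexact tensor product. The braiding allows one to take the tensor product of objects placed on any configuration of disjoint discs in $\C$.

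A \emph{factorizable perverse sheaf} is a sequence of $\cV$-valued perverse sheaves $\cP_m$ on $\Sym^m\C$, constructible for the stratification by multiplicities, with $\cP_0=\mathbf 1$. It comes with isomorphisms
\[
\cP_{m_1+\dots+m_l}\cong\cP_{m_1}\boxtimes\dots\boxtimes\cP_{m_l}\quad\text{over }\textstyle\prod_j\Sym^{m_j}U_j,
\]
for disjoint discs $U_j$. These must be compatible with moving, permuting and nesting the discs.

\begin{thm}[Kapranov--Schechtman {\cite[\S3.3]{KS}}]\label{thm.KS}
Factorizable perverse sheaves are equivalent to graded bialgebras $A=\bigoplus_{m\ge0}A_m$ in $\cV$ with $A_0=\mathbf 1$. The object $A_m$ is the space of total vanishing cycles of $\cP_m$. The stalk of $\cP_m$ at the origin has cohomology $\Tor_s^A(\mathbf 1,\mathbf 1)_m$ in degree $-s$.
\end{thm}

Now let $K$ be a connected graded braided Hopf algebra over $\C$. Suppose it is generated by finitely many homogeneous primitive elements, the \emph{letters}, on which the braiding is diagonal: $u\otimes v\mapsto q_{uv}\,v\otimes u$. Order the letters, and order words lexicographically, a word being greater than its extensions. A word is \emph{standard} if it is greater than its nontrivial rotations. Each standard word determines an iterated braided commutator of its letters, called a \emph{super-letter}. Super-letters are ordered by their words.

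\begin{thm}[Kharchenko {\cite[Theorem 2 and Lemma 10]{Kh}}]\label{thm.Kh}
There is a set of super-letters, called hard, each with a height $2\le h(u)\le\infty$, such that the following hold.
\begin{enumerate}
\item The products $u_1^{a_1}\cdots u_l^{a_l}$ with $u_1<\dots<u_l$ hard and $a_j<h(u_j)$ form a basis of $K$.
\item Any other product of hard super-letters is a linear combination of lexicographically smaller basis elements of the same degree.
\item If $h(u)$ is finite, it equals the multiplicative order of $q_{uu}$.
\end{enumerate}
\end{thm}

\section{From Exponential Sums to Complex Geometry}\label{sec.complex}

\subsection{Independence of the characteristic}
Let $\bd,\be\in\mathbb N^k$ have sums $d,e$. Consider tuples of monic polynomials $f_i,g_j$ of degrees $d_i,e_j$. Let $\Omega=\Omega_{\bd,\be}$ be the locus where the roots of $\prod f_i$ and of $\prod g_j$ have the same power sums $\mathfrak p_1,\dots,\mathfrak p_N$. Let $u:\Omega\to\mathbb A^1$ be $1/n$ times the difference of their $n$-th power sums. Using \eqref{eq.wedge} and integrating over the $N$ free coefficients of $a$, we get
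\begin{equation}\label{eq.omega}
H_c^{2N-i}(\Mon_n,\wedge^{\bd}E\otimes\wedge^{\be}E^\vee)\cong H_c^{d+e-i}(\Omega,\Lp(u)).
\end{equation}

Call a $\Z_p$-scheme \emph{good} if its compactly supported $\ell$-adic cohomology sheaves on $\operatorname{Spec}\Z_p$ are lisse. By excision, a scheme with a stratification into good pieces is good. A scheme of finite type over $\Z[1/n!]$ is good for all large $p$.

\begin{lemma}\label{lem.hom}
Let $u:Y\to\mathbb A^1$ be a separated morphism of finite type over $\Z[1/n!]$, homogeneous of degree $n$ for an action of $\Gm$ on $Y$. For all $p>n$ at which $u^{-1}(0)$ and $u^{-1}(1)$ are good, the dimension of $H^j_c(Y_{\overline\F_p},\Lp(u))$ is the same. If $Y$ is an affine space with positive weights, it equals $\dim H^{2\dim Y-j}(Y(\C),u^{-1}(1))$.
\end{lemma}

\begin{proof}
Put $\mathcal G^j=R^ju_!\overline{\mathbb Q}_\ell$. Over $\overline\F_p$, its restriction to $\Gm$ is trivialized by the $n$-th power map, so it is tame. Let $\mathrm{sp}^j$ be the map from its stalk at $0$ to its generic stalk.

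The sheaf $\mathcal G^j\otimes\Lp$ has $H^0_c=\ker\mathrm{sp}^j$ and $H^2_c=0$. Its Euler characteristic is $\dim\mathcal G^j_0-\operatorname{rank}\mathcal G^j$. So the dimension in question is
\begin{equation}\label{eq.sp}
\dim\ker\mathrm{sp}^j+\dim\operatorname{coker}\mathrm{sp}^{j-1}.
\end{equation}
By hypothesis, $\mathcal G^j$ is lisse over $\Z_p$ along the zero section and along $\Gm$. Thus $\mathrm{sp}^j$ is a map of lisse sheaves on $\operatorname{Spec}\Z_p$, and \eqref{eq.sp} can be computed over $\C$.

Over $\C$, \eqref{eq.sp} is the $j$-th Betti number of the vanishing cycles of $Ru_!\C$ at $0$. Vanishing cycles commute with duality. By homogeneity, those of $Ru_*\C$ are $H^*(Y,u^{-1}(1))$. This gives the last claim.
\end{proof}

\begin{prop}\label{prop.indep}
For a $k$-bounded $\lambda$, the number $b_i(N,\lambda)$ is the same for all $p>\max(n,\|\lambda\|)$.
\end{prop}

\begin{proof}
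By \eqref{eq.koike}, \eqref{eq.omega} and Lemma~\ref{lem.hom}, it is enough to show that $u^{-1}(0)$ and $u^{-1}(1)$ in $\Omega$ are good when $p>\max(n,d,e)$. Say $d\ge e$, and put $F=\prod f_i$ and $G=X^{d-e}\prod g_j$. The equations of $\Omega$ say that
\[
F/G=1-uX^{-n}+O(X^{-n-1}).
\]

We use the following fact. The space of ordered configurations of points in $\mathbb P^1$ minus some of $0,1,\infty$ is the complement of a relative normal crossings divisor in a smooth proper $\Z_p$-scheme. So is its product with $\Gm$. A finite \'etale cover of such a space is tame along the boundary, by Abhyankar's lemma, and is therefore good (compare \cite[\S7]{EVW}). Taking invariants, the same holds for unordered configurations.

The locus $F=G$ is stratified by the coincidences among the roots and $0$. The strata are finite \'etale over configuration spaces of $\Gm$, so this locus is good.

Elsewhere $\varphi=F/G$ is a nonconstant rational function of degree less than $p$. Let $\Sigma\subset\mathbb P^1$ consist of $0,1,\infty$, the branch points of $\varphi$, and the images under $\varphi$ of the roots of $XFG$. Stratify by $\deg\varphi$, by the order of vanishing of $\varphi-1$ at $\infty$, and by $|\Sigma|$. Over each reduced stratum $\Sigma$ is \'etale, because the branch divisor and the images of the divisors of $X$, $F$ and $G$ all have multiplicities less than $p$.

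Let $\gamma\in\Gm$ be the leading coefficient of $\varphi-1$ at $\infty$. On $u^{-1}(1)$ it is constant. A point of a stratum is determined by $\Sigma$, by $\gamma$, and by the following finite data:
\begin{itemize}
\item a genus zero cover of $\mathbb P^1$, unramified outside $\Sigma$;
\item two points above $\Sigma$, which become $X=0$ and $X=\infty$;
\item a scaling of $X$ that produces the leading coefficient $\gamma$;
\item the multiplicities of the $f_i$ and $g_j$ at the points above $\Sigma$.
\end{itemize}
The monodromy groups of these covers have order prime to $p$. By the theory of tame covers \cite{Fu}, the data therefore form a finite \'etale cover of the space of pairs $(\Sigma,\gamma)$. The stratum is a union of connected components of this cover, so it is good.
\end{proof}

From now on $b_i(N,\lambda)$ denotes this common value. Since $\|\lambda\|\le kN$, it applies to all $p>kn$.

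\subsection{The vanishing cycles of the moment}
Until the end of Section~\ref{sec.vanish}, $k$ is \emph{even}. Fix a charge $c\in\Z$. For $N\ge0$ and $\epsilon\in\{0,1\}$, put $d=kN+c\epsilon$.

Let $B_{N,\epsilon}=\Sym^N\C\times\C^\epsilon$. A point of it is a monic polynomial $\omega=\prod_{i=1}^N(X-r_i)$, together with a marked point $t$ if $\epsilon=1$. Let $Y_{N,\epsilon}=B_{N,\epsilon}\times\C^d$, which is empty if $d<0$. On $Y_{N,\epsilon}$ define
\begin{equation}\label{eq.W}
W=\sum_{j=1}^da(x_j)-k\sum_{i=1}^Na(r_i)-c\epsilon\,a(t),\qquad\text{where } a'=\omega.
\end{equation}
The constant of integration cancels. The polynomial $W$ is translation invariant and weighted homogeneous of degree $N+1$. It vanishes on the locus $Y^0$ where the divisor
\[
\textstyle\sum_j[x_j]-k\sum_i[r_i]-c\epsilon[t]
\]
is zero.

All critical points of $W$ lie in $Y^0$. Indeed, the derivatives in the $x_j$ and $t$ show that this divisor is supported on the roots of $\omega$. The derivatives in $\omega$ show that every polynomial of degree at most $N$ sums to zero over it. (The motion of the $r_i$ does not contribute, since $a'(r_i)=0$.) So the divisor is zero.

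The projection $\mathrm{pr}:Y^0\to B_{N,\epsilon}$ is finite. Therefore
\begin{equation}\label{eq.P}
\cP_{N,\epsilon}=\bigl(\mathrm{pr}_*(\phi_W|_{Y^0})\otimes(\C^{2k})^{\otimes d}\bigr)^{\mathfrak S_d}[N+\epsilon+d]
\end{equation}
is a perverse sheaf on $B_{N,\epsilon}$ with an action of $\GL_{2k}$.

\begin{prop}\label{prop.stalk}
For $N\ge1$, the stalk of $\cP_{N,\epsilon}$ at the origin has cohomology
\[
\bigoplus_\lambda\mathbf S_{\nu(\lambda)}^{\oplus b_i(N,\lambda)}\quad\text{in degree } i-N-\epsilon,
\]
where $\lambda$ runs over the $k$-bounded weights of charge $c\epsilon$.
\end{prop}

\begin{proof}
If $\epsilon=1$, translate $t$ to $0$. The weight space of weight $\bd$ is then $H^{i+d}(Y',W^{-1}(1))$, where $Y'=\Mon_n\times\prod_j\Sym^{d_j}\mathbb A^1$ is an affine space of dimension $N+d$. By Lemma~\ref{lem.hom}, for large $p$ this has the same dimension as $H_c^{2N+d-i}(Y',\Lp(W))$. By \eqref{eq.wedge} and Lemma~\ref{lem.det}, the latter group is
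\[
H_c^{2N-i}(\Mon_n,\wedge^{\bd}E\otimes(\det E)^{-k}).
\]
Now apply \eqref{eq.cauchy} and compare characters.
\end{proof}

\section{The Diagonal Terms}\label{sec.diag}
When $\|\lambda\|\le N$, the numbers $b_i(N,\lambda)$ can be computed outright. The answer is the cohomological form of the arithmetic factor.

\begin{prop}\label{prop.stable}
Let $\lambda$ be $k$-bounded, with $\|\lambda\|\le N$.

\textup{(i)} If $b_i(N,\lambda)\ne0$, then $2\|\lambda\|\le3i+k^4$.

\textup{(ii)} If $N=3m$ and $\lambda=(3^m,(-1)^m,(-2)^m)$, then $b_{2m}(N,\lambda)\neq0$.
\end{prop}

\begin{proof}
By symmetry we may take the charge $c$ to be nonnegative. For $d=e+c\le N$, the variety $\Omega$ is $\{\prod f_i=X^c\prod g_j\}$, and $u=0$ on it. By \eqref{eq.omega}, we have to compute its Borel--Moore homology over $\C$. A class of degree $d+e-i$ will be said to have \emph{index} $i$.

Put
\[
R_c=\bigoplus_{j\ge0}\Sym^{j+c}\C^k\otimes\Sym^j\C^k,
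\]
and call $j$ the weight. Then $R=R_0$ is the Segre ring, and $R_c$ is an $R$-module. A point of $\bigsqcup\Omega_{\bd,\be}$ is a labelling of the points of $\C$ by monomials of $R$, almost all equal to $1$, except that the point $0$ is labelled by a monomial of $R_c$. Labels multiply when points collide.

Choose a finite simplicial set $\Gamma$ that realizes $\C\cup\{\infty\}$ and has $0$ and $\infty$ as vertices. Geometric realization commutes with finite limits and with quotients. So the labellings of the sphere are the realization of the labellings of $\Gamma$. We take chains relative to the labellings that are nontrivial at $\infty$. This shows that the Borel--Moore homology is that of the higher Hochschild complex \cite{Pi}
\[
R_c\otimes_RR^{\otimes\Gamma}\otimes_R\C,
\]
where $R$ acts at the vertex $0$ on the left and at $\infty$ on the right.

The factor $R^{\otimes\Gamma}\otimes_R\C$ is the double suspension of $R$ among augmented commutative differential graded algebras. Let $\sigma$ be the space of generators of the minimal free graded-commutative resolution of $R$. In characteristic zero, the double suspension is $\Sym(\sigma[2])$ with zero differential. Since $\Gamma$ is connected, the map from $R$ to it at the vertex $0$ is homotopic to the augmentation. The homology is therefore
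\begin{equation}\label{eq.stable}
\Tor^R(R_c,\C)\otimes\Sym(\sigma[2]).
\end{equation}

We go through the factors of \eqref{eq.stable}.
\begin{itemize}
\item A class of weight $j$ in $\Tor^R(R_c,\C)$ has homological degree at most $j$. So it has $d=j+c$ and index at least $d$.
\item The generators of weight $1$ form $\C^k\otimes\C^k$, in degree $0$. They have index $0$, and they exactly cancel the factor $\prod(1-y_iz_j)$ in \eqref{eq.koike}.
\item The generators of weight $2$ are the $\binom k2^2$ minors of size $2$, in degree $1$. They have $d=2$ and index $1$. They are odd, so each is used at most once in a monomial.
\item A generator of weight $j\ge3$ has degree at most $j-1$. So it has $d=j$ and index at least $j-1\ge2d/3$.
\end{itemize}
After the cancellation, every remaining class satisfies $3i\ge2d-\binom k2^2$. This proves (i).

For (ii), we have $c=0$ and $k\ge3$. The linear syzygies among the minors of a $3\times2$ matrix give generators of weight $3$ and degree $2$. They are even, have index $2$, and include a highest weight vector of weight $((1,1,1),(2,1))$ for $\GL_k\times\GL_k$. Its $m$-th power is a nonzero highest weight vector of index $2m$. Its weight is $((m,m,m),(2m,m))=((\lambda^+)',(\lambda^-)')$.
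\end{proof}

\section{A Hopf Algebra Behind the Moments}\label{sec.hopf}
Near a cluster of roots of $\omega$, the other roots only multiply $\omega$ by a unit. We show that this unit affects the vanishing cycles only through their monodromy.

\subsection{Removing a unit}
Let $U_1,\dots,U_l$ be disjoint discs. Let $Y_U\subset\prod_jY_{N_j,\epsilon_j}$ and $B_U\subset\prod_jB_{N_j,\epsilon_j}$ be the open sets where all the points of the $j$-th factor lie in $U_j$.

A \emph{twist} is a tuple $g=(g_j)$ of holomorphic functions on $U_j\times B_U$. Let $W_g$ be the sum over $j$ of the functions \eqref{eq.W}, now formed with $a_j'=e^{g_j}\omega_j$. Let $\cP_g$ be the complex on $B_U$ obtained from $W_g$ as in \eqref{eq.P}. Thom--Sebastiani identifies $\cP_0$ with $\boxtimes_j\cP_{N_j,\epsilon_j}$.

\begin{lemma}\label{lem.triv}
Let $g$ depend holomorphically on a parameter in $\C^m$. Near any point of $\C^m\times Y_U^0$, there is a change of coordinates over $\C^m$ that turns $W_g$ into a sum of functions \eqref{eq.W}, one for each cluster of coinciding points. It preserves all coincidences among the $r_i,t,x_j$, and commutes with permutations of the $x_j$.
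\end{lemma}

\begin{proof}
First take a single cluster, with $N$ roots, located at $0$. Suppose that $a'=e^g\omega$, where $g$ depends on $X$ and on external parameters only. For $\tau\in[0,1]$ put $a_\tau=\int_0^Xe^{\tau g}\omega$.

If $N\ge1$ and $\omega$ is near $X^N$, the functions $1$ and $\int_0^Xe^{\tau g}X^j$, for $0\le j\le N-2$, form a basis of the holomorphic functions modulo $\omega$. Weierstrass division gives a unique polynomial $\dot\omega$ of degree at most $N-2$, and a unique holomorphic $v(X)$, such that
\[
\partial_\tau a_\tau+\int_0^Xe^{\tau g}\dot\omega+v\,a_\tau'\quad\text{is independent of } X.
\]
If $N=0$, take $v=-\partial_\tau a_\tau/a_\tau'$. At $\omega=X^N$ we have $\partial_\tau a_\tau=O(X^{N+1})$, so $\dot\omega=0$ and $v(0)=0$ there.

Let $\omega$ flow along $\dot\omega$, and let the points of the line flow along $v$. The origin is stationary, so the flow exists near it for $0\le\tau\le1$. It preserves $a_\tau$ up to an additive constant. Hence it carries roots of $\omega$ to roots of $\omega$, and it preserves $W$. We obtain a local biholomorphism $\Psi_g$ with $W_g=W_0\circ\Psi_g$. It depends holomorphically on the parameters, and fixes the origin for all their values.

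In general, each cluster sees its own factor of $\omega$ times a unit. This unit depends on the parameter and on the point $y$ of $Y_U$. Treat $y$ as a further external parameter, and let $\Psi_{g(y)}$ be the product over the clusters of the maps just constructed. The base point $y_0$ is fixed by every $\Psi_{g(y)}$. So the map $y\mapsto\Psi_{g(y)}(y)$ has the same derivative at $y_0$ as $\Psi_{g(y_0)}$, and is a local biholomorphism.
\end{proof}

The functions \eqref{eq.W} are translation invariant. So the lemma shows that the vanishing cycles of the whole family give a complex on $\C^m\times B_U$ that is locally constant on the product of $\C^m$ with each coincidence stratum. It also shows that this complex restricts to $\cP_g$ on each slice. This has two consequences.

First, $\cP_{N,\epsilon}$ is constructible for the stratification by coincidences.

Second, there are parallel transport isomorphisms $\cP_g\cong\cP_{g'}$. Since the twists form a vector space, they do not depend on any choice of path. They are defined through families, so they commute with restriction to smaller discs and with Thom--Sebastiani.

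For a single disc, $W_{2\pi i}=W_0$. The transport from $0$ to $2\pi i$ is thus an automorphism $\theta$ of $\cP_{N,\epsilon}$. It is the usual monodromy.

\subsection{Factorization}
Let $\cV$ be the category of finite-dimensional algebraic representations of $\GL_{2k}$ that are graded by $(N,\epsilon)\in\mathbb N\times\{0,1\}$ and carry an automorphism $\theta$. The tensor product is the usual one, with the part of degree $\epsilon=2$ discarded. Put $D(N,\epsilon)=N+\epsilon+kN+c\epsilon$. For $v,v'$ of degrees $(N,\epsilon),(N',\epsilon')$, the braiding is
\begin{equation}\label{eq.braid}
v\otimes v'\longmapsto(-1)^{D(N,\epsilon)D(N',\epsilon')}\,v'\otimes\theta^{N'}v.
\end{equation}
Push $\cP_{N,\epsilon}$ forward along the finite map $B_{N,\epsilon}\to\Sym^{N+\epsilon}\C$. Let $\cP_m$ be the sum of these sheaves over $N+\epsilon=m$. The Cousin resolutions of \cite{KS} are functorial, so the grading, the action and $\theta$ make $\cP_m$ a $\cV$-valued perverse sheaf.

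\begin{prop}\label{prop.fact}
The $\cP_m$ form a factorizable perverse sheaf with values in $\cV$.
\end{prop}

\begin{proof}
Suppose that the disc $U_j$ contains $N_j$ roots of $\omega$ and $\epsilon_j$ marked points. On $Y^0$ it then contains exactly $kN_j+c\epsilon_j$ of the $x$'s. Choose a branch $\ell_{ij}$ of $\log(z-w)$ on $U_i\times U_j$ for each $i\ne j$. The restriction of $\cP_{N,\epsilon}$ to $B_U$ is then $\cP_g$, for the twist
\[
g_i(X)=\sum_{j\ne i}\ \sum_{\omega_j(r)=0}\ell_{ij}(X,r).
\]
Transport to $g=0$, followed by Thom--Sebastiani, gives the required isomorphism.

This isomorphism takes $\theta$ to $\theta\otimes\dots\otimes\theta$. It is locally constant when the discs move and the branches follow them. It is also compatible with nesting, because going in two steps only changes the path along which we transport.

It remains to identify the braiding. Adding $2\pi i$ to $\ell_{ij}$ adds $2\pi iN_j$ to $g_i$, and so changes the isomorphism by $\theta^{N_j}$ on the $i$-th factor. For discs placed in order along the real axis, take $\arg(z-w)$ near $0$ when $i>j$ and near $\pi$ when $i<j$. A counterclockwise half-turn of two discs takes $\ell_{21}$ to the standard branch, and takes $\ell_{12}$ to the standard branch plus $2\pi i$. This gives the factor $\theta^{N'}$ in \eqref{eq.braid}.\footnote{Other conventions replace $\theta$ by $\theta^{-1}$, or the braiding by its mirror image. Nothing below is affected.} Finally, Thom--Sebastiani is commutative for the unshifted complexes. The shifts by $D(N,\epsilon)$ in \eqref{eq.P} therefore contribute the Koszul sign in \eqref{eq.braid}.
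\end{proof}

Theorem~\ref{thm.KS} now gives a bialgebra $H\oplus M$ in $\cV$, where $H$ has $\epsilon=0$ and $M$ has $\epsilon=1$. We grade both by $N$. The braided Hopf algebra $H$ does not depend on $c$. Since $k$ is even, its braiding on $H_N\otimes H_{N'}$ is
\begin{equation}\label{eq.braidH}
v\otimes v'\longmapsto(-1)^{NN'}v'\otimes\theta^{N'}v.
\end{equation}

\begin{prop}\label{prop.H}
Put $V=\wedge^k\C^{2k}$, and let $\overline M=\C\otimes_HM$, a right $H$-module.

\textup{(i)} $H_1=V$, and $\theta=1$ on it.

\textup{(ii)} The eigenvalues of $\theta$ on $H_2$ are cube roots of unity.

\textup{(iii)} $\Tor_2^H(\C,\C)_2=\mathbf S_{(2^k)}$.

\textup{(iv)} For $N\ge1$, we have $\Tor^H_{N-i}(\overline M,\C)_N=\bigoplus_\lambda\mathbf S_{\nu(\lambda)}^{\oplus b_i(N,\lambda)}$, summed over the $k$-bounded $\lambda$ of charge $c$.
\end{prop}

\begin{proof}
(i) For $N=1$ and $\epsilon=0$ we have $W=\frac12\sum_{j=1}^k(x_j-r_1)^2$. The vanishing cycles have rank one. The group $\mathfrak S_k$ acts on them by the sign, and the monodromy is $(-1)^k=1$.

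(ii) The cokernel of the product $V\otimes V\to H_2$ is $\Tor_1^H(\C,\C)_2$. This is part of the stalk of $\cP_{2,0}$ at the origin. There $W$ has degree $3$, so $\theta^3=1$.

(iii) By Proposition~\ref{prop.stalk}, this group is $\bigoplus\mathbf S_{\nu(\lambda)}^{\oplus b_0(2,\lambda)}$, summed over $\lambda=(j,-j)$. For large $p$ the monodromy group contains $\mathrm{SL}_2$, so only $j=0$ contributes.

(iv) The part of the bar complex of $H\oplus M$ with $\epsilon=1$ is the two-sided bar complex of $M$, shifted by one. So the stalk of $\cP_{N,1}$ in degree $i-N-1$ is the homology of $\C\otimes^L_HM\otimes^L_H\C$ in homological degree $N-i$ and internal degree $N$.

By Proposition~\ref{prop.stalk}, it remains to see that $M$ is free as a left $H$-module. Choose a graded linear section $\overline M\to M$. The product map $H\otimes\overline M\to M$ is onto. Its composite with the map $M\to H\otimes\overline M$ induced by the coproduct is unitriangular with respect to the degree in $\overline M$. So it is also injective.
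\end{proof}

\section{Where the Constant $1/3$ Comes From}\label{sec.slope}
Let $\Lambda$ be the exterior algebra of $V$. The braiding on $V\otimes V$ is minus the flip. Hence the iterated coproducts $H_j\to V^{\otimes j}$ form an algebra map from $H$ to the signed shuffle algebra of $V$. The maps
\[
v_1\otimes\dots\otimes v_j\longmapsto\frac1{j!}\,v_1\wedge\dots\wedge v_j
\]
form an algebra map from the signed shuffle algebra to $\Lambda$. Composing, we get an equivariant map of graded algebras $\pi:H\to\Lambda$ that is the identity on $V$.

\begin{prop}\label{prop.slope}
Put $h_2=\dim H_2$. If $3s>N+h_2$, then $\Tor^H_s(\overline M,\Lambda)_N=0$.
\end{prop}

\begin{proof}
The module $\overline M$ is filtered by trivial modules in nonnegative degrees. So it is enough to treat $\Tor^H(\C,\Lambda)$. Passing to associated graded objects, for compatible filtrations on an algebra and a module, can only increase the dimensions of these groups. We do this three times to reach the setting of Theorem~\ref{thm.Kh}.

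First use the coradical filtration of $H$ and the filtration of $\Lambda$ by degree. For $v\in V$, the element $v^2$ is primitive. It therefore becomes zero in the associated graded Hopf algebra.

Next use the powers of the augmentation ideals. The resulting Hopf algebra is generated by a graded, $\theta$-stable space of primitive elements. Its generators of degree at least $2$ act by zero on $\Lambda$.

Lastly, choose a Jordan basis for $\theta$ on these generators. Give the basis vectors weights, equal to zero on $V$, such that the nilpotent part of $\theta$ lowers weights. In the associated graded for these weights, $\theta$ is replaced by its semisimple part.

We arrive at a Hopf algebra $K$ generated by primitive letters with diagonal braiding. Since $N$ is fixed, we may discard the letters of degree greater than $N$, so that finitely many remain. Order the letters so that those in $V$ are the smallest, and apply Theorem~\ref{thm.Kh}.

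A standard word that begins with a letter from $V$ uses only such letters. If it has length at least $2$, its super-letter is zero, because these letters anticommute. So the hard super-letters are of two kinds:
\begin{itemize}
\item the letters from $V$, which have height $2$;
\item larger super-letters, which we call \emph{heavy}. These have degree at least $2$ and act by zero on $\Lambda$.
\end{itemize}
The kernel $J$ of $K\to\Lambda$ is thus spanned by the basis elements that end in a heavy super-letter.

A heavy super-letter $u$ of degree $2$ is a single letter. By \eqref{eq.braidH} and Proposition~\ref{prop.H}(ii), $q_{uu}$ is the square of a cube root of unity. In particular $q_{uu}\ne-1$, so
\begin{equation}\label{eq.height}
h(u)\ge3\quad\text{for each of the at most $h_2$ heavy super-letters of degree } 2.
\end{equation}

By Theorem~\ref{thm.Kh}(2), we can degenerate once more, by the lexicographic order. This replaces $K$ by the monomial algebra generated by the hard super-letters, with relations $vu=0$ for $v>u$ and $u^{h(u)}=0$. For this algebra, $J=\bigoplus_{u\text{ heavy}}Ku$. For $1\le a<h(u)$, the left annihilator of $u^a$ is
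\[
Ku^{h(u)-a}\oplus\bigoplus_{v>u}Kv,
\]
where the first summand is absent if $h(u)=\infty$.

Iterating gives a free resolution of $\Lambda=K/J$ (compare \cite{An}). Its generators in homological degree $s$ are indexed by families $(s_u)_{u\text{ heavy}}$ with $\sum s_u=s$, where $s_u\le1$ if $h(u)=\infty$. Such a generator has internal degree $\sum_u e_u(s_u)\deg u$. Here $e_u(0)=0$, $e_u(1)=1$ and $e_u(j+2)=e_u(j)+h(u)$.

If $\deg u\ge3$, the term for $u$ is at least $3s_u$. If $\deg u=2$, it is at least $3s_u-1$, by \eqref{eq.height}. So the internal degree is at least $3s-h_2$.
\end{proof}

Without \eqref{eq.height}, the same argument would give only $2s\le N$, and hence the exponent $3/4$.

\section{The Vanishing Theorem}\label{sec.vanish}

\begin{thm}\label{thm.vanish}
If $\lambda$ is $k$-bounded and $b_i(N,\lambda)\ne0$, then
\[
i\ge\tfrac23\min(N,\|\lambda\|)-C_k.
\]
\end{thm}

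\begin{proof}
Increasing $k$, we may assume that it is even. Let $c$ be the charge of $\lambda$. Put $S=\Sym V^*$ and $v=\dim V$. None of the constants below depends on $c$.

\textbf{A complex of free $S$-modules.}
Let $Q$ be the bar complex that computes $\overline M\otimes^L_H\Lambda$. Then $\overline M\otimes^L_H\C=Q\otimes^L_\Lambda\C$. Compute the right side with the Koszul resolution of $\C$ over $\Lambda$, and take the graded dual. This gives an equivariant complex $F=Q^*\otimes S$ of free graded $S$-modules, with $F\otimes_S\C=Q^*$.

Index $F$ by $i=N-s$, so that the differential lowers $i$ and $S$ preserves it. By Proposition~\ref{prop.H}(iv),
\begin{equation}\label{eq.HF}
H_i(F)_N=\Ext_H^{N-i}(\overline M,\C)_N=\bigoplus_\lambda(\mathbf S_{\nu(\lambda)}^*)^{\oplus b_i(N,\lambda)}.
\end{equation}
Replace $F$ by its equivariant minimal model, whose generators are the homology of $Q^*$. By Proposition~\ref{prop.slope}, each $F_i$ is then finitely generated, in degrees at most $(3i+h_2)/2$.

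The ring $S=\Ext_\Lambda(\C,\C)$ acts on \eqref{eq.HF} through $\Ext_H(\C,\C)$. By Proposition~\ref{prop.H}(iii), all the irreducible summands of $\Sym^2V^*$ other than $\mathbf S_{(2^k)}^*$ act by zero. These are the Pl\"ucker quadrics, which generate the ideal of $\mathrm{Gr}$ in $\operatorname{Proj}S$. So the sheaf $\mathcal H_i$ attached to $H_i(F)$ is an equivariant coherent sheaf on $\mathrm{Gr}$. It therefore has a finite filtration whose quotients are bundles $\mathcal E_{\alpha,\beta}$.

\textbf{The bundles that occur.}
Suppose that $\mathcal E_{\alpha,\beta}$ occurs in $\mathcal H_i$. For large $N'$ we have $H_i(F)_{N'}=H^0(\mathrm{Gr},\mathcal H_i(N'))$, and this contains $\mathbf S^*_{(\alpha+N',\beta)}$. By \eqref{eq.HF} and \eqref{eq.tail}, there is then a $k$-bounded weight $\mu$ of charge $c$ with
\[
b_i(N',\mu)\ne0\quad\text{and}\quad|\mu^+|=|\beta|.
\]
The number $\|\mu\|=|\beta|+\max(0,-c)$ does not depend on $N'$. So Proposition~\ref{prop.stable}(i) applies once $N'$ is large, and gives
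\begin{equation}\label{eq.beta}
2\bigl(|\beta|+\max(0,-c)\bigr)\le3i+k^4.
\end{equation}

\textbf{Descending to the given $N$.}
If $2N<3(i+v)+h_2$, there is nothing to prove. Otherwise, for every $j\le i+v$, the sheaf $\widetilde F_j(N)$ on $\operatorname{Proj}S=\mathbb P^{v-1}$ is a sum of line bundles of nonnegative degree. It has no higher cohomology, and its space of sections is $(F_j)_N$. The terms with $j>i+v$ do not affect hypercohomology in degree $-i$. Hence
\[
H_i(F)_N=\mathbb H^{-i}(\mathbb P^{v-1},\widetilde F(N)).
\]

By the hypercohomology spectral sequence, $\mathbf S^*_{\nu(\lambda)}$ occurs in $H^j(\mathrm{Gr},\mathcal E_{\alpha,\beta}(N))$, for some $0\le j\le k^2$ and some constituent $\mathcal E_{\alpha,\beta}$ of $\mathcal H_{i+j}$. So $\nu(\lambda)$ is given by \eqref{eq.bott}. A decreasing rearrangement can only lower the sum of the last $k$ entries. Thus $|\lambda^+|\le|\beta|$, by \eqref{eq.tail}. Now \eqref{eq.beta} gives
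\[
2\|\lambda\|\le3(i+k^2)+k^4.\qedhere
\]
\end{proof}

\section{Proofs of the Main Theorems}\label{sec.proofs}

\subsection{The hypothesis holds with $w=n/3+C_k$}
\begin{proof}[Proof of Theorem~\ref{thm.hyp}(i)]
A sheaf $\mathcal F$ covered by the hypothesis is a summand of some $E_\lambda$ with $\lambda$ $k$-bounded. In turn, $E_\lambda$ is a summand of $E^{\otimes|\lambda^+|}\otimes(E^\vee)^{\otimes|\lambda^-|}$. We must therefore have $\|\lambda\|>N$. By Proposition~\ref{prop.indep} and Theorem~\ref{thm.vanish}, $b_i(N,\lambda)=0$ for $i<2N/3-C_k$. By \eqref{eq.leray}, $H^j_c(\Prim_n,E_\lambda)=0$ for $j>4n/3+C_k$.
\end{proof}

\subsection{The constant $1/3$ is optimal}
\begin{proof}[Proof of Theorem~\ref{thm.hyp}(ii)]
Write $N=3m$, and put
\[
\lambda=(3^m,(-1)^m,(-2)^m),\qquad\mu=(3^m,(-1)^{m-1},(-2)^{m+1}).
\]

The sheaf $E_\mu$ is geometrically irreducible, and the entries of $\mu$ lie in $[-\tilde r,r]$. Suppose it were a geometric summand of $E^{\otimes a}\otimes(E^\vee)^{\otimes b}$ with $a,b\le N$. Restricting to $\mathrm{SL}_N$, we would get $\|\mu+(j^N)\|\le N$ for some $j\in\Z$. But this quantity is at least $3m+1$ for $j\le0$, and at least $4m$ for $j\ge1$. So $E_\mu$ is covered by the hypothesis.

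Formula \eqref{eq.omega} holds on $\Prim_n$, with $\Omega$ replaced by $\Gm\times\Omega$ and $u$ multiplied by the coordinate on $\Gm$. Since $\|\lambda\|=N$, the function $u$ vanishes for all the terms of \eqref{eq.koike} that contribute to $E_\lambda$. Hence
\[
\dim H_c^{2n-i}(\Prim_n,E_\lambda)=b_i(N,\lambda)+b_{i-1}(N,\lambda).
\]
This is nonzero for $i=2m$, by Proposition~\ref{prop.stable}(ii). By Pieri's rule $E_\lambda$ is a summand of $E_\mu\otimes E$. Using \eqref{eq.wedge} with $d=1$, we get
\[
H_c^{2n-2m+1}\bigl(\Prim_n\times\mathbb A^1,\ E_\mu\otimes\Lp(a(x))\bigr)\neq0.
\]

Now change variables to $\tilde a(X)=a(X+x)-a(x)$. The sheaf $E$ at $a$ is the sheaf $E$ at $\tilde a$ tensored with $\Lp(a(x))$. Since $\mu$ has charge $-1$, the sheaf above is the pullback of $E_\mu$ by $\tilde a$. The variable $x$ then contributes only a shift by $2$. So $H_c^j(\Prim_n,E_\mu)\ne0$ for $j=2n-2m-1=n+m$, and the hypothesis fails for $w<m$.
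\end{proof}

\subsection{The moments}
\begin{proof}[Proof of Theorem~\ref{thm.main}]
Sawin \cite[Theorem 1.4]{Sa} proved the following. If $\mathrm H(n,k,k,w)$ holds, with $w\le n$, $n>2k+1$ and $p\ne2$, then \eqref{eq.main} is valid with the error term
\[
O_k\bigl(n^{2k}(k+2)^{(k+1)n}q^{(w-n)/2}\bigr).
\]
The hypothesis is trivial for $w=n$. So Theorem~\ref{thm.hyp}(i) allows us to take $w=\min(n,\lceil n/3+C_k\rceil)$, which gives \eqref{eq.main}.

For \eqref{eq.zeta}, start with distinct shifts, replace each $\delta$ by $\delta+it$, multiply by $q^{ikNt}$, and average over a period of $t$. On the right side, only the Euler factor of $Z$ at the prime $X$ depends on $t$, and averaging turns $Z$ into $Z_0$. Now let $\cD\to0$. By the functional equation,
\[
\epsilon_\chi^{-k}q^{ikNt}L(\tfrac12+it,\chi)^{2k}=|L(\tfrac12+it,\chi)|^{2k}.
\]
Finally, since $q>n$, we have $n^{2k}(k+2)^{(k+1)n}q^{C_k}\le q^{\varepsilon n}$ for $n\ge n_0(k,\varepsilon)$. Multiplying by $|\mathcal S_n|\le T$ gives the error $O(T^{2/3+\varepsilon})$.
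\end{proof}

\end{document}
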